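# The Singular Series of the Multidimensional Tarry Problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** The singular series in Tarry's problem is a moment of complete exponential sums. Hua determined in 1952 which moments converge for polynomials in one variable. We solve the problem for polynomials of total degree at most $k$ in any number $d$ of variables. The $r$th moment converges exactly when $r>\binom{d+k}{d+1}+d+1$ if $k\ge3$, and exactly when $r>2d+4$ if $k=2$. For separate degree bounds $k_1,\dots,k_d$ with maximum $k\ge12$, the condition is $r>\frac k2\prod_j(k_j+1)+2$. We also find the exact number of variables from which the associated congruences have the expected number of solutions, up to a factor $q^\varepsilon$, for every modulus $q$.

## I. Introduction

Asymptotic formulas for systems of Vinogradov type contain two local factors, the singular integral and the singular series. Each is a moment of an oscillating average, and it converges only when the order of the moment exceeds a *convergence exponent*. For polynomials of degree $k\ge3$ in one variable, Hua showed that the exponent of the series is $k(k+1)/2+2$ [2]. The exponent of the integral was found by Arkhipov, Karatsuba, and Chubarikov, who also introduced the multidimensional problem [3], [4].

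In several variables, most attention has gone to the integral. Its exponent is known for total degree two, and for every total degree in two variables (see [5] and its references). A lower bound in all dimensions follows from [6]. The complex integral in one variable is treated in [7].

Less is known about the series. Put $K=\binom{d+k}{d+1}$. For total degree $k$, the pointwise bound on complete sums gives convergence for $r>(d+1)K$ [4], [8]. The sharp mean value theorem of [9] gives convergence above its critical exponent, which is at least $2K$. Lower bounds for one system in two variables appear in [10]. To our knowledge, the exponent has not been determined for any $d\ge2$ and $k\ge3$. It cannot be read off from the real integral, because one needs estimates that are uniform in the prime, and these depend on the complex singularities of the system.

Our aim is to determine this exponent. One step uses a Gaussian integral from the analysis of double-scattering channels by Shin and Win [1]. They integrate out a Gaussian factor to obtain a reciprocal determinant, read an exponent from the number of large directions, and treat coalescing nodes by confluent Vandermonde determinants. We apply the Gaussian integral to the *perturbations of a phase*, and we bound the resulting determinant by a confluent formula in several variables. Counting generic ranks is not enough, since nearly degenerate configurations can dominate, as they do even for double scattering [11]. We therefore keep track of all singular values.

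Our results are the following.

- We find the convergence exponent of the singular series for all total-degree systems, and for all rectangular systems of largest degree at least 12.
- We find the sharp number of variables for the expected upper bound on the number of solutions modulo $q$. With more variables, the system has rational singularities.
- We bound the distribution function of the corresponding oscillatory integral over $\mathbb C$.

Several other ideas are borrowed. The link between rational singularities and point counts is from [12]–[14]. Semialgebraic geometry was brought to Tarry's problem in [5]. We also use steepest descent in homological form [15] and a broad–narrow alternative in the manner of [16].

Section II defines the systems. Section III gives the convergence exponent, and Section IV gives the two results on which it rests. Section V concludes. Appendix I recalls facts on semialgebraic sets, Appendix II contains the determinant estimates, and Appendix III contains the proofs of the theorems.

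*Notation:* We write $e(t)=e^{2\pi it}$ and $\langle v\rangle=(1+|v|^2)^{1/2}$. The letter $p$ denotes a prime, and vol denotes Lebesgue measure. Constants $C$ and implied constants may depend on the system and on $\varepsilon$.

## II. The Diophantine Systems

We consider two families of exponent sets $\mathcal A\subset\mathbb Z_{\ge0}^d$. Put $N=|\mathcal A|$, $n=N-1$, and $K=\sum_{\alpha\in\mathcal A}\alpha_d$.

- **(T) Total degree.** Here $\mathcal A=\{|\alpha|\le k\}$ with $k\ge2$. Then $K=\binom{d+k}{d+1}$, and we set $\kappa=K+d$.
- **(R) Rectangular.** Here $\mathcal A=\{\alpha:\alpha_j\le k_j\text{ for all }j\}$ with $1\le k_j\le k_d=k$ and $k\ge12$. Then $K=kN/2$, and we set $\kappa=K+1$.

Let $X_s$ be the scheme in $2sd$ variables defined by the $n$ equations
$$F_\alpha:=x_1^\alpha+\dots+x_s^\alpha-x_{s+1}^\alpha-\dots-x_{2s}^\alpha=0,\qquad \alpha\in\mathcal A\setminus\{0\}.$$
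For $P=\sum_{\alpha\in\mathcal A\setminus\{0\}}a_\alpha x^\alpha$ with coefficients modulo $q$, put
$$S(P,q)=q^{-d}\sum_{x\bmod q}e(P(x)/q),\qquad A(q;r)=\sum_{\gcd(q,(a_\alpha))=1}|S(P,q)|^r .$$
The *singular series* is $\mathfrak S(r)=\sum_{q\ge1}A(q;r)$. The function $A(\cdot\,;r)$ is multiplicative, and orthogonality gives
$$M_s(q):=q^{n-2sd}\,\#X_s(\mathbb Z/q)=\sum_{q'\mid q}A(q';2s).\tag{1}$$

## III. Convergence Exponent

**Theorem 1.** *For systems (T) with $k\ge3$ and for systems (R), the series $\mathfrak S(r)$ converges if and only if $r>\kappa+1$. For (T) with $k=2$, it converges if and only if $r>\kappa+2=2d+4$.*

*Proof:* See Appendix III-E. ∎

For $k\ge3$, divergence is caused by the moduli $p^k$ and by phases that vanish to high order near a hyperplane. For $k=2$, prime moduli already cause it. The quadratic case is also accessible through Gauss sums and is included for completeness.

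**Example 1.** For $d=1$ we recover Hua's theorem. For cubic polynomials in two and three variables, the exponents are 13 and 19. The pointwise bound gives 30 and 60.

## IV. Congruences and Complex Oscillatory Integrals

### A. Congruences

**Theorem 2.** *The following hold for both families.*

1. *If $2s\ge\kappa$, then $X_s$ is a reduced complete intersection over $\mathbb C$, and $M_s(p^m)\ll m^{2sd}$ for all $p$ and $m\ge1$. Hence $M_s(q)\ll q^\varepsilon$. This last bound fails if $2s<\kappa$.*
2. *If $2s>\kappa$, then $X_s$ is irreducible with rational singularities over $\mathbb C$. For large $p$, we have $M_s(p^m)=1+O(1/p)$ uniformly in $m$. If $2s=\kappa$ and $p>k$, then $M_s(p^m)$ is unbounded in $m$.*

*Proof:* See Appendix III-D. ∎

### B. The Complex Integral

Let $V\cong\mathbb C^N$ be spanned by the monomials $z^\alpha$, $\alpha\in\mathcal A$, and let $V_0=\{P\in V:P(0)=0\}$. Put
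$$J(P)=\int_{\mathbb C^d}e^{2i\operatorname{Re}P(z)-|z|^2}\,d\mathrm{vol}(z).$$

**Theorem 3.** *For $\varepsilon>0$ and $0<\delta\le1$,*
$$\operatorname{vol}\{P\in V_0:|J(P)|\ge\delta\}\ll\delta^{-\kappa-\varepsilon}.$$

*Proof:* See Appendix III-B. ∎

The two parts of $\kappa$ have separate origins. A determinant accounts for $K$, and the choice of an ellipsoid on which the integral concentrates accounts for $\kappa-K$.

## V. Conclusions

We extended Hua's theorem on the singular series to every dimension and every total degree, and to rectangular systems of largest degree at least 12. We have not determined the exponent for the remaining rectangular systems. The singular integral over $\mathbb R$ is a separate question and is not treated here.

## Appendix I. Semialgebraic Sets

A semialgebraic set or map has *bounded complexity* if it is described by boundedly many polynomials of bounded degree, with arbitrary coefficients. The bounds below depend only on the complexity, the ambient dimension, and the order of smoothness.

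- **(S1)** First-order definitions and semialgebraic choice preserve bounded complexity. A semialgebraic map is $C^1$ off a set of lower dimension. A set of dimension at most $m$ in a ball of radius $L$ has $m$-volume $O(L^m)$ and $O(1)$ components. Two points of one component are joined within it by a path of length $O(L)$ [17], [18].
- **(S2)** By Hardt triviality, a compact set with finitely many closed subsets has a compatible triangulation from a finite list of combinatorial types, with simplices of bounded complexity [17]. Stokes' formula holds for semialgebraic chains [19].
- **(S3)** (Yomdin–Gromov [20].) A subset of the unit cube of dimension at most $m$ is the union of the images of $O(1)$ maps on $(0,1)^m$. These maps have bounded complexity and $C^j$ norm at most 1, for any prescribed $j$.

## Appendix II. Some Determinants

### A. A Gaussian Volume Bound

For $P\in V$ and $L\ge1$, put $Z_L(P)=\{z:|z|\le L,\ |P(z)|\le L\}$ and
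$$D_L(P)=\max_{z_1,\dots,z_N\in Z_L(P)}\frac{|\det(z_a^\alpha)|}{\prod_a\langle\nabla P(z_a)\rangle}.$$
We take $D_L(P)=0$ if $Z_L(P)$ is empty.

Suppose that $D_L(P)>0$. Take maximizing points, and define $Q_a\in V$ by $Q_a(z_a)=\langle\nabla P(z_a)\rangle$ and $Q_a(z_b)=0$ for $b\ne a$. Cramer's rule and maximality give
$$|Q_a|\le\langle\nabla P\rangle\quad\text{on }Z_L(P).\tag{2}$$
The coefficient determinant of the $Q_a$ has modulus $1/D_L(P)$. Hence any $N$ linear functionals $\lambda_b$ on $V$ satisfy
$$D_L(P)\,|\det(\lambda_b(Q_a))|=|\det(\lambda_b(z^\alpha))|.\tag{3}$$

**Lemma 1.** *For $\tau>0$, we have $\operatorname{vol}\{P\in V:D_L(P)\ge\tau\}\ll L^{2N}\tau^{-2}$.*

*Proof:* On this set, choose maximizing points $z_a(P)$ semialgebraically. Put $w_a=P(z_a)$ and $H(P)=(z_a,w_a)_{a\le N}$. For almost every $P$ in the set and every perturbation $Q\in V$,
$$Q(z_a)=dw_a(Q)-\nabla P(z_a)\cdot dz_a(Q).$$
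By Cauchy–Schwarz, $\sum_a|Q(z_a)|^2\langle\nabla P(z_a)\rangle^{-2}\le|dH(Q)|^2$. Integrating out $Q$ as in [1, Lemma 1] gives
$$\frac{\pi^N}{\det(dH^TdH)^{1/2}}=\int_Ve^{-|dH(Q)|^2}dQ\le\int_Ve^{-\sum_a|Q(z_a)|^2\langle\nabla P(z_a)\rangle^{-2}}dQ\le\frac{\pi^N}{\tau^2}.$$
So some real $2N\times2N$ minor of $dH$ has modulus $\gg\tau^2$. The coordinates of $H$ are bounded by $L$, and any $2N$ of them define a map with $O(1)$ isolated points in each fiber. By the area formula, the modulus of each minor has integral $O(L^{2N})$. ∎

### B. Confluent Determinants

For (T), put $N_i=\binom{i+k-1}{i}$ and $K_i=\binom{i+k-1}{i+1}$. Then $\sum_{i=0}^dN_i=N$. Since $N_i+K_i=N_{i+1}$ and $N_{d+1}=K$,
$$N_l+\sum_{i=l}^dK_i=K.\tag{4}$$

**Lemma 2.** *Let $\psi_i:\mathbb C^i\to\mathbb C^d$, $0\le i\le d$, be polynomial maps. Put $x_i=\psi_i(0)$ and*
$$\Delta_i=\det\big(\partial_1\psi_i(0),\dots,\partial_i\psi_i(0),\,x_{i+1}-x_i,\dots,x_d-x_i\big).$$
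*In case (T), consider the $N$ functionals sending $Q$ to the Taylor coefficients of order less than $k$ of $Q\circ\psi_0,\dots,Q\circ\psi_d$. Their determinant on the monomials is $\pm\Delta_0^k\prod_{i=1}^d\Delta_i^{K_i}$.*

*Proof:* By continuity we may assume $\Delta_0\neq0$. Let $\xi_0,\dots,\xi_d$ be barycentric coordinates for $x_0,\dots,x_d$. The products $\xi^\gamma$ with $|\gamma|=k$ form a basis of $V$ with coefficient determinant $\pm\Delta_0^{-K}$. Group them by the largest $j$ with $\gamma_j>0$.

Along $\psi_i$ we have $\xi_i=1+O(t)$, and $\xi_l=O(t)$ for $l\ne i$. The groups with $j<i$ therefore vanish to order $k$, and the matrix is block triangular.

Let $A_i$ be the derivative at 0 of $(\xi_0,\dots,\xi_{i-1})\circ\psi_i$. Then $\det A_i=\pm\Delta_i/\Delta_0$. The $i$th diagonal block is triangular by degree, with diagonal blocks $\operatorname{Sym}^mA_i$ for $0\le m<k$. Its determinant is $(\det A_i)^{K_i}$. The total is $\pm\Delta_0^K\prod_{i\ge1}(\Delta_i/\Delta_0)^{K_i}$, and (4) with $l=1$ gives the formula. ∎

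**Lemma 3.** *In case (R), let $B$ be an invertible $d\times d$ matrix with unit rows and least singular value $\sigma$. Then the map $Q\mapsto Q(Bt)$ from $V$ to $\mathbb C[t]$ has an $N\times N$ minor of modulus $\gg|\det B|^K\sigma^{-N}$.*

*Proof:* We reorder the rows from last to first, using only that every $k_j\le k$. Write $a_l$ for the distance from row $l$ to the span of the earlier rows. Choose row $d$ with $a_d\le\sqrt d\,\sigma$.

Suppose that row $l$ has been chosen. Some remaining row is within $2da_l$ of the span of row $l$ and the other remaining rows. This is trivial if $a_l\ge1/2$. Otherwise the projection of row $l$ to the span of the remaining rows has a coefficient of modulus at least $1/(2d)$. Take such a row as row $l-1$.

Project rows $l-1$ and $l$ orthogonally to rows $1,\dots,l-2$, and let $\lambda_l$ be the sine of the angle between the projections. Then $\lambda_l\le2da_l/a_{l-1}$. Since $a_1=1$, we get $\prod_{l\ge2}\lambda_l\ll\sigma$. For one parity of $l$, the product is therefore $\ll\sigma^{1/2}$. Form the blocks $\{l-1,l\}$ for that parity, and leave the other indices single.

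A unitary change of $t$ alters the largest minor by a bounded factor, so we may take $B$ lower triangular. Entries outside the diagonal blocks only move degree to earlier blocks. It therefore suffices to take a tensor product of minors of the diagonal blocks. A single index contributes $a_l^{Nk_l/2}\ge a_l^K$.

Consider a pair with degrees $k',k''$, row lengths $b',b''\le1$, and sine $\lambda$. Its determinant has modulus $b'b''\lambda$. Normalizing the two rows contributes at least $(b'b'')^K$. It leaves the substitution $z=t_1$, $z'=\gamma t_1+\lambda t_2$, where $|\gamma|^2+\lambda^2=1$. If $\lambda\ge1/2$, this has a minor $\gg1$. Otherwise consider
$$(z'-\gamma z)^mz^iz'^j,\qquad 0\le m\le\min(k',k''),\quad i\le k'-m,\quad j\le k''-m,$$
with one pair $(i,j)$ for each $m$ and each value of $i+j$. These $(k'+1)(k''+1)$ polynomials have bounded coefficients. Their lowest terms in $t_2$ are $\lambda^m\gamma^jt_2^mt_1^{i+j}$, and these monomials are distinct.

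Exactly $(k'+1-m)(k''+1-m)$ of the polynomials have index at least $m$. The mean index is thus at most
$$\sum_{m=1}^k\frac{(k+1-m)^2}{(k+1)^2}=\frac{k(2k+1)}{6(k+1)}\le\frac k2-2,$$
because $k\ge12$. In either case the pair contributes $\gg(b'b''\lambda)^K\lambda^{-2N}$. Multiplying over the blocks proves the lemma. ∎

## Appendix III. Proofs

### A. An Alternative for a Single Phase

Call a complex affine function $\ell$ *admissible* if $|\nabla\ell|=1$ in case (T), and if $\ell=z_j-\text{const}$ in case (R).

**Lemma 4.** *There is a constant $C_0$ with the following property. For every integer $A\ge1$ there is $c_A\in(0,1)$ such that, if $\Lambda$ is large in terms of $A$ and $P\in V$ satisfies $|J(P)|\ge\delta\ge\Lambda^{-A}$, then one of the following holds.*

(a) *For some nonempty finite sum $W=\Lambda^2\sum_j|\ell_j|^2$ with admissible $\ell_j$, repetitions allowed,*
$$\Big|\int e^{2i\operatorname{Re}P-|z|^2-W}\,d\mathrm{vol}\Big|\ge c_A\delta .$$

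(b) *For some $\mu\in\mathbb C$, we have $D_{\Lambda^5}(P-\mu)\ge\Lambda^{-C_0}\delta^{K/2}$.*

*Proof:* Implied constants may depend on $A$, but exponents written as $C$ do not.

*Step 1: Moving the contour.* Let $h=\operatorname{Im}P$, and let $\theta_t$ be the flow of the real vector field $\nabla h/\langle\nabla h\rangle$. Its speed is at most 1 and it preserves $\operatorname{Re}P$. Along it, $dh/dt\ge\max(0,|\nabla P|-1)$.

Let $\Sigma$ be the compact set of $z$ with $|z|\le2\Lambda$ such that, for every $\rho\in(0,\Lambda^{-2}]$, some $\zeta$ satisfies
$$|\zeta-z|\le\rho,\qquad|P(\zeta)-P(z)|\le\Lambda,\qquad|\nabla P(\zeta)|\le2\Lambda/\rho.\tag{5}$$
Define also
$$U=\{(z,z'):|z|,|z'|\le2\Lambda,\ |z-z'|\le2\Lambda^{-2},\ h(z)\ge h(z')\},$$
$$U'=\{(z,z')\in U:h(z)-h(z')\ge\Lambda\ \text{ or }\ |z|\ge\Lambda/2\}.$$
These sets have bounded complexity.

Deform $\Gamma_0=\{(x,x):|x|\le\Lambda\}$ by $x\mapsto(\theta_tx,\theta_{-t}x)$ for $0\le t\le\Lambda^{-2}$. The deformation stays in $U$, and its boundary stays in $U'$. If an endpoint lies outside $U'$, then $h$ varies by less than $\Lambda$ along both trajectories. Averaging $dh/dt$ over their last $\rho$ units of time gives (5), so the endpoint lies in $\Sigma\times\Sigma$.

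By (S2), $\Gamma_0$ is therefore homologous in $U$ to a simplicial chain in $\Sigma\times\Sigma$ plus one in $U'$. The coefficients can be taken bounded, because there are finitely many combinatorial types. Let $\Gamma\subset U\cap(\Sigma\times\Sigma)$ be the support of the first chain.

Let $f$ be entire in $(z,\bar z')$, and $O(1)$ on $U$ and on the diagonal. The form
$$f\exp\big(iP(z)+i\overline{P(z')}-z\cdot\bar z'\big)\,dz\wedge d\bar z'$$
is closed. Its exponential factor is $O(1)$ on $U$ and $O(e^{-\Lambda})$ on $U'$. Stokes' formula and (S1) give
$$\Big|\int f(z,z)e^{2i\operatorname{Re}P-|z|^2}d\mathrm{vol}\Big|\ll\int_\Gamma|f|\,|dz\wedge d\bar z'|+e^{-\Lambda/2}.\tag{6}$$

*Step 2: Charts.* By (S1), the set $\{|\zeta|\le3\Lambda,\ |\nabla P|\le2\Lambda^3\}$ has $O(1)$ components, and $P$ varies by $O(\Lambda^4)$ on each. Using (5) with $\rho=\Lambda^{-2}$, we partition $\Sigma$ into $O(1)$ semialgebraic sets $\Sigma_\mu$ on which $P=\mu+O(\Lambda^4)$.

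For each nonempty $\Sigma_\mu$, the set $Z_{\Lambda^5}(P-\mu)$ has interior. Fix polynomials $Q_a$ satisfying (2) and (3) for $P-\mu$ and $L=\Lambda^5$.

Put $c=3d+4$. For $\rho=\Lambda^{-j}$ with integer $2\le j\le A+2d+c$, choose a solution $\zeta_\rho(z)$ of (5) semialgebraically. By (2), the map
$$\Psi(z)=\Big(\frac z\Lambda,\ \frac{\zeta_\rho(z)-z}\rho,\ \frac\rho\Lambda Q_a(\zeta_\rho(z))\Big)_{\rho,a}$$
is bounded on $\Sigma_\mu$. Apply (S3) to the image of each $\Gamma\cap(\Sigma_\mu\times\Sigma_{\mu'})$ under $\Psi\times\Psi$. This covers $\Gamma$ by $O(1)$ charts defined on $(0,1)^{2d}$. Each of the two components $\phi$ of a chart satisfies, with $\phi_\rho=\zeta_\rho\circ\phi$,
$$\|\phi\|_{C^{dk}}\ll\Lambda,\qquad\|\phi_\rho-\phi\|_{C^{dk}}\ll\rho,\qquad\|Q_a\circ\phi_\rho\|_{C^{dk}}\ll\Lambda/\rho.\tag{7}$$

Regard $D\phi(u)$ as a complex $d\times2d$ matrix. Let its singular values be $\sigma_1\ge\dots\ge\sigma_d$, with orthonormal singular vectors satisfying $D\phi(u)v_l=\sigma_le_l$. Call $(\phi,u)$ *heavy* if $\sigma_1\cdots\sigma_d\ge(\delta/\Lambda)^{1/2}$.

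For a heavy pair, $\Lambda^{-A-2d}\le\sigma_l<\Lambda^2$. Let $\beta_l$ be the integer power of $\Lambda$ with $\beta_l\le\sigma_l<\Lambda\beta_l$, and put $\beta_0=1$. The *type* of the pair is $(\mu,\beta_1,\dots,\beta_d)$. There are $O(1)$ types.

For $0\le i\le d$, put $\rho_i=\Lambda^{-c}\beta_i$. Take the Taylor polynomial of degree $dk$ of $\phi_{\rho_i}$ at $u$, and evaluate it at $u+\sum_{l\le i}t_lv_l$. This defines a map $\psi:\mathbb C^i\to\mathbb C^d$, the *$i$th germ* of the pair. By (7),
$$\psi(0)=\phi(u)+O(\rho_i),\qquad\partial_l\psi(0)=\sigma_le_l+O(\rho_i),\tag{8}$$
and the Taylor coefficients of $Q_a\circ\psi$ of order at most $dk$ are $O(\Lambda/\rho_i)$.

*Step 3: A criterion for (a).* Suppose that all heavy points $\phi(u)$ lie in $O(1)$ sets $\{|\ell_j|\le\Lambda^{-2}\}$ with admissible $\ell_j$. Take
$$f(z,z')=\prod_j\Big(1-\exp\big(-\Lambda^2\ell_j(z)\overline{\ell_j(z')}\big)\Big)^{A+d+1}.$$
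On $U$ we have $\operatorname{Re}\,\ell_j(z)\overline{\ell_j(z')}\ge-\Lambda^{-4}$, so $f=O(1)$.

We estimate (6) in the charts. By the Hadamard–Fischer inequality, the density of $|dz\wedge d\bar z'|$ is at most the product of the singular values of both components. Where neither component is heavy, it is at most $\delta/\Lambda$. Elsewhere it is $O(\Lambda^{2d})$, while $f=O(\Lambda^{-2(A+d+1)})$. The left side of (6) is thus at most $\delta/2$.

On the diagonal, $1-f$ is a combination of $O(1)$ functions $e^{-W}$ with bounded coefficients. Hence (a) holds.

*Step 4: Case (T).* If the heavy points of each type lie within $\Lambda^{-2}$ of a union of $d$ hyperplanes, Step 3 applies. Otherwise fix a type for which this fails.

Choose heavy pairs of this type in succession, with points $y_0,\dots,y_d$ and singular vectors $e_{i,l}$. We can choose $y_j$ at distance more than $\Lambda^{-2}$ from each of the spaces
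$$y_i+\operatorname{span}(e_{i,1},\dots,e_{i,i},\,y_{i+1}-y_i,\dots,y_{j-1}-y_i),\qquad i<j,$$
since there are at most $d$ of them and each has dimension less than $d$. It follows that
$$|\det(e_{i,1},\dots,e_{i,i},\,y_{i+1}-y_i,\dots,y_d-y_i)|\ge\Lambda^{-2d}.$$

Let $\psi_i$ be the $i$th germ of the $i$th pair. Divide the derivative columns of $\Delta_i$ by their singular values. By (8), the result differs from the last determinant by $O(\Lambda^{d-c})$. Thus $|\Delta_i|\ge\frac12\Lambda^{-2d}\beta_1\cdots\beta_i$. Lemma 2, (3), and (4) now give
$$D_{\Lambda^5}(P-\mu)\ge\Lambda^{-C}\prod_{i=1}^d\beta_i^{N_i}(\beta_1\cdots\beta_i)^{K_i}=\Lambda^{-C}(\beta_1\cdots\beta_d)^K.$$
Since $\beta_1\cdots\beta_d\ge\Lambda^{-d}(\delta/\Lambda)^{1/2}$, this is (b).

*Step 5: Case (R).* By (S1), the $j$th coordinate $\phi_j$ maps $\{u:|\nabla\phi_j|<\Lambda^{-3}\}$ into $O(1)$ discs of radius $\Lambda^{-2}$. So Step 3 applies unless there is a heavy pair for which every row of $D\phi(u)$ has length at least $\Lambda^{-3}$.

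Let $\psi$ be the $d$th germ of such a pair, and put $B=D\psi(0)$. By (8), the rows of $B$ have lengths in $[\Lambda^{-4},\Lambda^2]$, its least singular value is at most $2\sigma_d$, and $|\det B|\ge\frac12\sigma_1\cdots\sigma_d$. After we normalize the rows, Lemma 3 gives $N$ Taylor coefficients of $Q(Bt)$ with determinant at least $\Lambda^{-C}\delta^{K/2}\sigma_d^{-N}$ in modulus.

The same coefficients of $Q\circ\psi$ have the same determinant, because in the basis $(z-\psi(0))^\alpha$ their matrix is triangular by degree. Each is $O(\Lambda/\rho_d)$ on the $Q_a$, so (3) gives (b). ∎

### B. Proof of Theorem 3

Fix a large integer $A$. We may assume that $\delta$ is small, and we put $\Lambda=\delta^{-1/A}$. Let $|J(P)|\ge\delta$, and write $c'=c_{A+1}$.

*Finding an ellipsoid.* Starting from $w_0=e^{-|z|^2}$, we construct Gaussians
$$w_j=\vartheta_je^{-|g_j^{-1}z|^2}\le w_0,\qquad g_jz=a_j+B_jz,\qquad\eta_j:=|\det B_j|^2\le\Lambda^{-2j},$$
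such that
$$\vartheta_j\eta_j|J(P\circ g_j)|=\Big|\int e^{2i\operatorname{Re}P}w_j\,d\mathrm{vol}\Big|\ge c'^j\delta.$$
In case (R), each $B_j$ is diagonal.

The inequality $w_j\le w_0$ forces $\|B_j\|\le1$ and $\vartheta_j\le e^{-|a_j|^2}$. Since $|J|\le\pi^d$, for large $\Lambda$ we obtain
$$j\le A+1,\qquad|a_j|\le\Lambda,\qquad\eta_j\ge\delta\Lambda^{-2},\qquad|J(P\circ g_j)|\ge\delta/(\Lambda\eta_j).$$

Apply Lemma 4 to $P\circ g_j$, with parameter $A+1$ and level $|J(P\circ g_j)|$. In case (a), put $w_{j+1}=w_je^{-W\circ g_j^{-1}}$. The Hermitian part of $W$ has an eigenvalue at least $\Lambda^2$, so $\eta_{j+1}\le\Lambda^{-2}\eta_j$. Since $j$ is bounded, case (b) eventually occurs. Dropping the index, we have
$$D_{\Lambda^5}(P\circ g-\mu)\ge\Lambda^{-C}(\delta/\eta)^{K/2}.\tag{9}$$

*Counting ellipsoids.* Let $b_l\le1$ be the singular values of $B$. Up to a unitary factor, $g^{-1}z=((\nu_l\cdot z-t_l)/b_l)_l$ with orthonormal $\nu_l$ and $|t_l|\le\Lambda$. Round $b_l$ down to a power $b_l'$ of 2.

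In case (T), multiply each pair $(\nu_l,t_l)$ by a suitable phase, and round $\nu_l$ to accuracy $b_l'\Lambda^{-2}$ in a fixed net of size $O((\Lambda^2/b_l')^{2d-2})$. In case (R), the $\nu_l$ are the coordinate vectors. In both cases, round $t_l$ to the lattice $b_l'\mathbb Z[i]$.

Call the resulting map $g'$, and let $\eta'\asymp\eta$ be its real Jacobian. The map $g^{-1}g'$ and its inverse have bounded coefficients. There are $O((A\log\Lambda)^d)$ choices of $(b'_l)$, and each allows at most $\Lambda^C\prod_l(b'_l)^{-2(\kappa-K)}$ maps. So $g'$ belongs to a list of at most $\Lambda^C\delta^{-(\kappa-K)}$ maps that does not depend on $P$.

Transporting the maximizing points in (9) gives
$$D_{\Lambda^6}((P-\mu')\circ g')\ge\Lambda^{-C}(\delta/\eta')^{K/2}\qquad\text{whenever }|\mu'-\mu|\le1.$$
Composition with $g'$ has real Jacobian $\eta'^K$ on $V$ in case (T), and at least $\eta'^K$ in case (R). By Lemma 1, the polynomials $P-\mu'$ that satisfy this inequality for a fixed $g'$ have volume at most
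$$\Lambda^C\eta'^{-K}(\delta/\eta')^{-K}=\Lambda^C\delta^{-K}.$$
Sum over $g'$ and apply Fubini's theorem in the constant term. The set in the theorem has volume at most $\Lambda^C\delta^{-\kappa}=\delta^{-\kappa-C/A}$. Take $A>C/\varepsilon$. ∎

### C. A Lower Bound

**Lemma 5.** *For $p>k$, $j\ge1$, and $r\ge1$, we have $A(p^{jk};r)\ge(1-1/p)\,p^{j(\kappa-r)}$.*

*Proof:* Write $x=(y,x_d)$ and $u=x_d-\ell(y)$. Here $\ell$ is affine in case (T) and constant in case (R), with coefficients in $\{0,\dots,p^j-1\}$. Consider
$$P=\sum_{i=1}^kp^{j(k-i)}u^iG_i(y)\pmod{p^{jk}},$$
where $x_d^iG_i$ has exponents in $\mathcal A$, the coefficients of $G_i$ run modulo $p^{ji}$, and $G_k(0)$ is a unit. There are $(1-1/p)p^{j\kappa}$ choices, and all are primitive.

They are distinct modulo constants. Indeed, the coefficient of $x_d^k$ determines $G_k$. The coefficient of $x_d^{k-1}$ is $-kG_k\ell$ modulo $p^j$, which determines $\ell$. The other $G_i$ are then determined.

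Averaging $e(P(x)/p^{jk})$ over $G_1(0)$ gives 1 if $p^j\mid u$, and 0 otherwise. The normalized sum therefore has mean $p^{-j}$. Removing the constant term does not change its modulus, and Jensen's inequality completes the proof. ∎

### D. Proof of Theorem 2

The two negative assertions follow from Lemma 5 and (1).

*Singularities.* Push the measure $e^{-|x|^2}d\mathrm{vol}$ on $\mathbb C^{2sd}$ forward by $F=(F_\alpha)$. Its Fourier transform is $|J|^{2s}$. Esseen's concentration inequality gives, for each bounded set $\Omega$,
$$\operatorname{vol}\{x\in\Omega:|F(x)|\le1/R\}\ll_\Omega R^{-2n}\int_{P\in V_0,\ \|P\|\le R}|J(P)|^{2s}dP.\tag{10}$$
By Theorem 3, the integral is $O(1)$ if $2s>\kappa$. If $2s=\kappa$, splitting it at $|J|=R^{-2n}$ shows that it is $O(R^\varepsilon)$.

Let $2s\ge\kappa$. Then $|F|^{-2t}$ is locally integrable for $t<n$, so the log canonical threshold of $(F)$ is at least $n$. This threshold is at most the codimension of any component. Hence $X_s$ is a complete intersection.

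Suppose that $dF$ has rank less than $n$ along a component. Near a general point of it, there are coordinates in which $|F|\ll|y_1|+\dots+|y_{n-1}|+|y_n|^2$. The threshold would then be at most $n-\frac12$. So $X_s$ is generically reduced, and being Cohen–Macaulay, it is reduced.

Now let $2s>\kappa$, and let $\omega=dx/dF$ be the generator of the dualizing sheaf. Letting $R\to\infty$ in (10) near the smooth points shows that $\omega$ is square integrable on bounded subsets of $X_s$. It therefore extends holomorphically to a resolution.

In particular, $\omega$ comes from the normalization, so the conductor is trivial and $X_s$ is normal. It has rational singularities by Kempf's criterion [21, Theorem 5.10]. These are canonical, since $X_s$ is Gorenstein. Finally, $X_s$ is a cone, so it is connected and hence irreducible.

*Counting.* Take a log resolution of $(F)$ over $\mathbb Q$ that is an isomorphism off $X_s$ and is the blow-up of $X_s$ over its smooth locus. Let its divisors $E_i$ have multiplicities $e_i\ge1$ and log discrepancies $\nu_i$. The threshold bound says that $\nu_i\ge ne_i$.

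Let $E_I^\circ$ be the set of points lying on exactly the divisors indexed by $I$. For large $p$, the $p$-adic change of variables [22], [23] gives
$$M_s(p^m)=\sum_I\frac{\#E_I^\circ(\mathbb F_p)(p-1)^{|I|}}{p^{2sd}}\sum_{\substack{h\in\mathbb Z_{\ge1}^I\\ \sum h_ie_i\ge m}}p^{\,mn-\sum h_i\nu_i}.\tag{11}$$
The outer coefficients are $O(1)$. Each inner sum is at most $\sum_{j\ge m}j^{2sd}2^{m-j}\ll m^{2sd}$. For each of the finitely many other primes, a finite cover of the resolution by $p$-adic charts gives the same bound. This proves part 1.

Let $2s>\kappa$, and let $E_0$ be the divisor dominating $X_s$. It has $e_0=1$ and $\nu_0=n$, and it is birational to $X_s\times\mathbb P^{n-1}$. For a complete intersection with canonical singularities, all the other divisors satisfy $\nu_i\ge ne_i+1$ [12]. Summing first over $h_0$, if it occurs, shows that the terms of (11) with $I\neq\{0\}$ total $O(1/p)$, uniformly in $m$. It remains to prove that
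$$\#E_0^\circ(\mathbb F_p)=p^{2sd-1}(1+O(1/p)).\tag{12}$$

The fibers of a resolution of canonical singularities are rationally chain connected [24]. A rational map from $X_s$ to an abelian variety is therefore a morphism. It is constant, because $X_s$ is a union of lines through 0. A smooth projective model of $E_0$ thus has trivial Albanese variety and first Betti number zero. Poincaré duality and the Weil conjectures [25] give (12). ∎

### E. Proof of Theorem 1

By multiplicativity, $\mathfrak S(r)$ converges exactly when $\sum_p\sum_{m\ge1}A(p^m;r)$ does.

*Divergence.* Lemma 5 with $j=1$ gives divergence at $r=\kappa+1$, and hence below it. For $k=2$, there are $\gg p^{d+1}$ polynomials $t\,\ell(x)^2$ modulo constants, with $t\not\equiv0$ and $\ell$ nonconstant affine. For odd $p$ each has $|S|=p^{-1/2}$. This gives divergence at $r=2d+4$.

*Pointwise bounds.* For primitive $P$ we use the following, where implied constants absorb the small primes.

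1. $|S(P,q)|\ll q^{-1/(2k)}$. This follows from the bound $q^{-1/k+\varepsilon}$ in [4, Ch. 2].
2. $|S(P,p^m)|\ll1/p$ for $m\ge2$. Summing over $x+p^{m-1}z$ leaves only the $x$ with $\nabla P(x)\equiv0\pmod p$, and these have density $O(1/p)$.
3. $|S(P,p)|\ll p^{-1/2}$. This is Weil's bound, applied in a direction on which the top-degree form is nonzero.
4. $|S(P,p)|\ll1/p$ unless $P$ is *composite*, meaning that $P=G\circ H$ over $\overline{\mathbb F}_p$ with $G$ univariate of degree at least 2.

We prove the last bound by Hooley's moment method [26]. If $P$ is not composite, then $P-\lambda$ is absolutely irreducible for all but $O(1)$ values of $\lambda$ [27]. For $q=p^j$, put $T_j(t)=\sum_{x\in\mathbb F_q^d}e(\operatorname{Tr}(tP(x))/p)$. Parseval's identity and the Lang–Weil bound give
$$\sum_{t\in\mathbb F_q^*}|T_j(t)|^2=q\sum_{\lambda\in\mathbb F_q}\big(\#P^{-1}(\lambda)-q^{d-1}\big)^2\le Cq^{2d-1}.\tag{13}$$

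By [25], [28], we have $T_j(1)=\sum c_\omega\omega^j$, where the $\omega$ are distinct Weil numbers of integer weight and the $c_\omega$ are nonzero integers with $\sum|c_\omega|\ll1$. We may assume that the sum is nonempty. Let $w$ be the largest weight.

For $t\in\mathbb F_p^*$, the sequence $T_j(t)$ is a Galois conjugate of $T_j(1)$. The mean of $|T_j(t)|^2p^{-jw}$ over $j$ is therefore at least 1. If $w\ge2d-1$, then (13) forces $p-1\le C$. So $w\le2d-2$ for large $p$, which is bound 4.

*Convergence for odd $\kappa$.* Let $2s=\kappa+1$ and $r=2s+\epsilon$ with $\epsilon>0$. For large $p$, Theorem 2(2), (1), and bound 1 give
$$\sum_{m\ge1}A(p^m;r)\ll p^{-1-\epsilon/(2k)}.$$
For each remaining prime, Theorem 2(1) gives $A(p^m;r)\ll m^Cp^{-m\epsilon/(2k)}$. The total is finite.

*Convergence for even $\kappa$.* Theorem 2(1) gives $A(p^m;\kappa)\ll m^C$. If $k=2$, bounds 1–3 give
$$A(p^m;\kappa+2+\epsilon)\ll m^Cp^{-1-m\epsilon/(2k)},$$
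which is summable over $p$ and $m$. If $k\ge3$, bounds 1, 2, and 4 give the same estimate at $r=\kappa+1+\epsilon$, apart from the composite phases with $m=1$.

Suppose that there are $O(p^E)$ composite phases. By bound 3 they contribute $O(p^{E-r/2})$, so it suffices to show that $2E+2\le\kappa+1$. In case (R) we may take $E=n$, since $2N\le K$.

In case (T), put $L_i=\binom{d+i}{d}$. Normalize $H$ so that $H(0)=0$ and one coefficient equals 1. Then $G(0)=0$, $\deg G\le k$, and $\deg H\le\lfloor k/2\rfloor\le k-2$. The composite phases thus lie on a variety of bounded degree and of dimension at most $E=k+L_{k-2}-2$.

Now $K=\sum_{i<k}L_i$, with $L_{k-1}\ge L_{k-2}+1$ and $L_i\ge i+1$. Therefore
$$\kappa+1\ge2L_{k-2}+3+\tfrac12(k-1)(k-2)=2E+2+\tfrac12(k-3)(k-4)\ge2E+2 .$$
This completes the proof. ∎
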